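\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\begin{document}
\title[Sturm--Liouville operators for orthogonal polynomials]{Orthogonal polynomials and Sturm--Liouville operators: the Krall--Sheffer and Bochner--Krall problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

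\begin{abstract}
We study the positive measures on $\R^d$ whose spaces of orthogonal polynomials of each total degree are eigenspaces of a differential operator.
For operators of order two this is the Krall--Sheffer problem, which we solve in every dimension: the solutions are parametrized by Euclidean Jordan algebras.
For compactly supported measures and $d\geq2$ we obtain the classification for operators of arbitrary order.
The support must be the trace-one section of a symmetric cone and the weight a product of powers of determinants.
For $d=1$ the same method solves the Bochner--Krall problem for all positive measures, with the answer conjectured by Magnus.
We also show that, for $d\geq2$, differentiation maps first-order Sobolev orthogonal polynomials to Lebesgue orthogonal polynomials only for Gegenbauer weights on ellipsoids and for Gaussians.
\end{abstract}
\maketitle

\section{Introduction}

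\subsection{Purpose}\label{ssc:purpose}
Let $\Pi^d$ be the space of real polynomials in $d$ variables and $\Pi^d_n$ the subspace of those of total degree at most $n$.
We call a positive Borel measure $\mu$ on $\R^d$ \emph{nondegenerate} if $0<\int u^2\dd\mu<\infty$ for every nonzero $u\in\Pi^d$.
For such a measure, let $\cV_n=\cV_n(\mu)$ be the orthogonal complement of $\Pi^d_{n-1}$ in $\Pi^d_n$.
A \emph{spectral operator} for $\mu$ is a real linear differential operator $P$ of finite order, other than a multiple of the identity, such that, for some numbers $\lambda_n$,
\begin{equation}\label{spectral}
(\forall\,n\in\N_0)\ (\forall\,u\in\cV_n)\quad Pu=\lambda_n u.
\end{equation}

The weight $(1-\norm{x}^2)^\alpha$ on the unit ball has a spectral operator of order two, with $\lambda_n=n(n+d+2\alpha)$.
Figueroa \cite{Figueroa} builds on this Sturm--Liouville problem a theory of Sobolev orthogonal polynomials and of simultaneous approximation, and ends with the expectation that the techniques will carry over to other domains and weights.
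Our aim is to determine which domains and weights have such a Sturm--Liouville problem.

The answer is phrased in terms of Euclidean Jordan algebras, which we review in Section~\ref{sec:two}.
Let $J=J_1\oplus\dots\oplus J_s$ be one, decomposed into simple ideals.
Let $\Omega_J$ be the interior of its cone of squares and $K_J:=\{x\in\Omega_J\mid\tr x=1\}$.
For $\alpha\in(-1,\infty)^s$, put $W^J_\alpha(x):=\prod_j\det(x_j)^{\alpha_j}$, where $x_j$ is the component of $x$ in $J_j$.
The model measures are
\begin{subequations}\label{models}
\begin{align}
\label{bounded}
&W^J_\alpha(x)\dd x &&\text{on } K_J, && \dim J=d+1,\\
\label{unbounded}
&W^J_\alpha(x)\exp\left(-\tr x-\norm{w}^2/2\right)\dd x\dd w &&\text{on }\Omega_J\times\R^q, && \dim J+q=d.
\end{align}
\end{subequations}
Either factor may be absent in \eqref{unbounded}.
Two measures are \emph{equivalent} if one is a positive multiple of the image of the other under an affine bijection.
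For nondegenerate $\mu$ we prove the following.
\begin{enumerate}
\item[(I)] In every dimension, $\mu$ has a spectral operator of order two if and only if it is equivalent to one of the measures \eqref{models} (Theorem~\ref{thm:two}).
\item[(II)] If $d\geq2$ and $\mu$ has compact support, then $\mu$ has a spectral operator \emph{of some order} if and only if it is equivalent to a measure \eqref{bounded}. Every spectral operator is then a polynomial in the one of order two (Theorem~\ref{thm:compact}).
\item[(III)] If $d=1$, then $\mu$ has a spectral operator of some order if and only if it is equivalent to a Hermite, Laguerre or Jacobi measure, possibly with point masses added at finite endpoints where the exponent of the weight is a nonnegative integer (Corollary~\ref{cor:Magnus}).
\end{enumerate}

The simplex is $K_J$ for $J=\R^{d+1}$, and the ball is $K_J$ for a spin factor.
The remaining simple algebras give the sets of positive definite real, complex or quaternionic Hermitian matrices of trace one, and one exceptional body of dimension $26$.
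Direct sums of algebras correspond to joins of convex bodies.
For instance, the only bounded domains in $\R^3$ that carry a weight with a spectral operator are tetrahedra, ellipsoids and solid cones over ellipses.

Compactness cannot be dropped from (II); see Subsection~\ref{ssc:example}.
We also prove that the link between Sobolev and Lebesgue orthogonal polynomials used in \cite{Figueroa} is more rigid still: for $d\geq2$ it characterizes the weights of that work and the Gaussian, up to equivalence (Theorem~\ref{thm:Sobolev}).

\subsection{Related results}
For $d=1$ and order two, the classification goes back to Bochner \cite{Bochner}.
Krall \cite{Krall38} posed the problem for higher orders, proved that the order is even, and settled order four \cite{Krall40}.
The survey \cite{EKLW} describes the later history and two conjectures.
The first, due to Magnus, is that the measure is a classical one plus masses at the endpoints; see also \cite{KLY}, which studies finitely supported perturbations of classical functionals.
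The second is that the leading coefficient of the operator is a power of a polynomial of degree at most two.
The latter is proved in \cite{BRS} for a class of compactly supported measures, and the case of Jacobi type is studied in \cite{KwonLee}.
To our knowledge, both conjectures were open in general.
We prove the first for all positive measures and the second for all real quasi-definite functionals (Theorem~\ref{thm:one}).
Without positivity, derivatives of point masses can occur \cite{GHH}.
The existence of the operators in (III) is due to J.~and R.~Koekoek \cite{KK91,KK00}; our contribution is that the list is complete.

Krall and Sheffer \cite{KS} treated $d=2$ and order two.
Five of their families are orthogonal with respect to positive measures: those on the disk and on the triangle, and three products of Hermite and Laguerre weights.
These have well-known analogues in every dimension \cite{DunklXu}.
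Xu \cite{XuCone} found a further example on the solid cone, which underlies the approximation theory in \cite{XuFrames}.
The analogous problem for second-order difference operators is treated in all dimensions in \cite{IlievXu}.
We know of no earlier classification for differential operators when $d\geq3$, nor for operators of arbitrary order when $d\geq2$.
Allowing the eigenvalue to vary within $\cV_n$ leads to a different problem with more solutions, such as the cube; see \cite{BOZ} for the planar second-order case and \cite{Iliev} for examples of higher order.

The measures on $\Omega_J$ in \eqref{unbounded} are the Wishart laws \cite{FK}, and their second-order operators are known as generators of Wishart diffusions \cite{CKMT}.
The new content of (I) is therefore the converse implication.
Its closest precedent that we know is the theorem of Casalis \cite{Casalis91}, who obtains a Jordan algebra from an exponential family with homogeneous quadratic variance.
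Our use of iterated commutators is in the tradition of \cite{DG}, and that of weighted leading forms follows Dixmier \cite{Dixmier}.

\subsection{Notation and outline}
We write $\ell_a(x):=a\cdot x$ for $a\in\R^d$, and $E:=x\cdot\nabla$ for the Euler operator.
Given $P=\sum_\gamma c_\gamma\partial^\gamma$, we put $p_j(x,\xi):=\sum_{\abs{\gamma}=j}c_\gamma(x)\xi^\gamma$ and call $\sum_jp_j$ the symbol of $P$.
Given a linear map $T$ on $\Pi^d$, its component $T_k$ sends a homogeneous polynomial $u$ of degree $n$ to the homogeneous part of degree $n+k$ of $Tu$.

Section~\ref{sec:basic} contains elementary consequences of \eqref{spectral}.
Section~\ref{sec:two} deals with order two, where a compatibility condition among the moments turns out to be the Jordan identity.
Section~\ref{sec:higher} reduces higher orders to order two.
Its main step shows that every spectral operator is a polynomial in a quotient of differential operators whose eigenvalues are at most quadratic in $n$.
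Section~\ref{sec:misc} contains the result on Sobolev orthogonality, an example and a conclusion.

\section{Spectral operators and Pearson equations}\label{sec:basic}

The second part of the next proposition extends to several variables an observation of Krall \cite{Krall38}.

\begin{proposition}\label{pro:basic}
Let $P$ be a spectral operator of order $m$ for a nondegenerate measure $\mu$.
\begin{enumerate}
\item Each $c_\gamma$ belongs to $\Pi^d_{\abs{\gamma}}$. There is a polynomial $f$ with $1\leq\deg f\leq m$ such that $\lambda_n=f(n)$ and $P_0=f(E)$. The part of degree $j$ in $x$ of $p_j$ is a constant multiple of $(x\cdot\xi)^j$.
\item The order $m$ is even and, for all $\xi\in\R^d$ and $u\in\Pi^d$,
\begin{equation}\label{high-Pearson}
\int\left(\nabla_\xi p_m(x,\xi)\cdot\nabla u+2p_{m-1}(x,\xi)\,u\right)\dd\mu=0.
\end{equation}
\end{enumerate}
\begin{proof}
As $P$ preserves each $\Pi^d_n$, applying it to monomials gives $c_\gamma\in\Pi^d_{\abs{\gamma}}$ by induction.
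On homogeneous polynomials of degree $n$, $P_0$ acts as $\lambda_n$.
Applying it to $x_1^n$ shows that $\lambda_n$ is a polynomial in $n$ of degree at most $m$.
This polynomial is not constant because $P$ is not a multiple of the identity.
The last assertion of (1) holds because $E(E-1)\dotsm(E-j+1)$ has symbol $(x\cdot\xi)^j$.

Both $P$ and multiplication by $\ell_\xi$ are symmetric on $\Pi^d$.
The coefficient of $t^j$ in $\exp(-t\ell_\xi)P\exp(t\ell_\xi)$ is a multiple of a $j$-fold commutator of $P$ with $\ell_\xi$.
It is thus symmetric for even $j$ and skew for odd $j$.
For $j=m$ it is multiplication by $p_m(\cdot,\xi)$, which is symmetric, and nonzero for some $\xi$.
Hence $m$ is even.
For $j=m-1$ it is $Y:=\nabla_\xi p_m\cdot\nabla+p_{m-1}$, and \eqref{high-Pearson} is the relation $\int(Yu+u\,Y1)\dd\mu=0$.
\end{proof}
\end{proposition}

To an operator
\begin{equation}\label{second-order}
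\cL=\sum_{i,j}g_{ij}\partial_i\partial_j+\sum_ib_i\partial_i,\qquad g_{ij}=g_{ji},
\end{equation}
we associate $\Gamma(u,v):=\sum_{i,j}g_{ij}\,\partial_iu\,\partial_jv$.
The values of $\Gamma$ and $\cL$ on affine functions determine $\cL$.

\begin{proposition}\label{pro:Pearson}
A nonzero operator \eqref{second-order} is spectral for a nondegenerate measure $\mu$ if and only if there are constants $\kappa$ and $\beta$ such that $g_{ij}+\kappa x_ix_j\in\Pi^d_1$ and $b_i+\beta x_i\in\Pi^d_0$ for all $i,j$, and
\begin{equation}\label{Pearson}
(\forall\,\ell\in\Pi^d_1)\ (\forall\,u\in\Pi^d)\quad\int\left(\Gamma(\ell,u)+u\,\cL\ell\right)\dd\mu=0.
\end{equation}
In that case, $\lambda_n=-n(\beta+\kappa(n-1))$.
\begin{proof}
Necessity is contained in Proposition~\ref{pro:basic}.
Conversely, apply \eqref{Pearson} to the pairs $(x_i,v\,\partial_iu)$ and add over $i$.
This gives $\int v\,\cL u\dd\mu=-\int\Gamma(u,v)\dd\mu$, so $\cL$ is symmetric.
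It preserves each $\Pi^d_n$ and therefore each $\cV_n$.
For $u\in\cV_n$ and the stated $\lambda_n$, we have $\cL u-\lambda_nu\in\cV_n\cap\Pi^d_{n-1}=\{0\}$.
\end{proof}
\end{proposition}

We call \eqref{Pearson} the Pearson equation of $\cL$.
The sign of $\kappa$ will be read from a one-dimensional marginal.

\begin{proposition}\label{pro:marginal}
Let $\rho$ be a probability measure on $\R$ with finite moments, mean $0$ and variance $1$.
Let $Q(t)=1+\kappa+\gamma t-\kappa t^2$ and suppose that $\int t\,u\dd\rho=\int Q\,u'\dd\rho$ for all polynomials $u$.
Then $\kappa\geq0$.
If $\kappa>0$, the support of $\rho$ lies between the zeros of $Q$.
\begin{proof}
Suppose that $\kappa\neq0$.
The moments satisfy
\[
(1+\kappa n)\,m_{n+1}=n\gamma\,m_n+n(1+\kappa)\,m_{n-1},
\]
so they grow at most geometrically and $\rho$ has compact support.
Let $[t_-,t_+]$ be the convex hull of the support.
The function $\phi(t):=\int_{(t,\infty)}s\dd\rho(s)$ is positive on $(t_-,t_+)$, vanishes outside $[t_-,t_+]$, and satisfies $\phi'=-t\rho$ as a distribution.
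The hypothesis thus says that $Q\rho=\phi\dd t$.
Consequently $\phi'=-t\phi/Q$ on any open interval free of zeros of $Q$, and there $\phi$ is either identically zero or never zero.
Hence $Q(t_\pm)=0$.
As $Q\rho$ is a nonzero positive measure, $Q>0$ on $(t_-,t_+)$, so $\kappa>0$.
\end{proof}
\end{proposition}

\section{Operators of order two}\label{sec:two}

A real commutative algebra with product $\circ$ and multiplication operators $T_yz:=y\circ z$ is a \emph{Jordan algebra} if $[T_y,T_{y\circ y}]=0$ for all $y$.
A symmetric bilinear form is \emph{associative} if it makes every $T_y$ symmetric.
A \emph{Euclidean Jordan algebra} is a finite-dimensional Jordan algebra that has a unit $e$ and admits an associative inner product.
We use the following facts from \cite[Ch.~III, V and VII]{FK}.
\begin{enumerate}
\item[(J1)] A Euclidean Jordan algebra is a direct sum of simple ideals $J_j$, whose dimensions and ranks we denote by $d_j$ and $r_j$. The simple algebras are $\R$, the spin factors $\R\oplus\R^n$ with $n\geq2$, the Hermitian matrices of size at least $3$ over the reals, the complex numbers or the quaternions, and the Hermitian $3\times3$ matrices over the octonions.
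\item[(J2)] The form $\tr(y\circ z)$ is an associative inner product. On a simple algebra, every associative form is a multiple of it. The determinant of $J_j$ is a homogeneous polynomial of degree $r_j$, and the derivative of $\log\det$ at $x$ in the direction $y$ is $\tr(x^{-1}\circ y)$.
\item[(J3)] (Gindikin; see \cite[Sec.~VII.2--VII.3]{FK}.) For $\nu>0$ there is a tempered distribution $R_\nu$, supported in $\overline{\Omega_{J_j}}$, whose Laplace transform is $\det^{-\nu}$. If $\nu>d_j/r_j-1$, it is a positive multiple of $\det(x)^{\nu-d_j/r_j}\dd x$ on $\Omega_{J_j}$. Otherwise, it either fails to be a positive measure or is supported in $\{\det=0\}$.
\end{enumerate}

Given $\nu_1,\dots,\nu_s>0$ and $y\in J$, put
\[
\nu(y):=\sum_j\nu_j\tr y_j,\qquad\alpha_j:=\nu_j-d_j/r_j,\qquad t_y(x):=\tr(x\circ y).
\]
We define an operator $\cL^K$ on the hyperplane $\{\tr x=1\}$ and an operator $\cL^\Omega$ on $J$ by
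\begin{subequations}
\begin{align}
\label{LK}
\Gamma^K(t_y,t_z)&=t_{y\circ z}-t_yt_z,&\cL^Kt_y&=\nu(y)-\nu(e)\,t_y,\\
\label{LOmega}
\Gamma^\Omega(t_y,t_z)&=t_{y\circ z},&\cL^\Omega t_y&=\nu(y)-t_y.
\end{align}
\end{subequations}
The definition \eqref{LK} is consistent because $t_e=1$ on the hyperplane and both right-hand sides vanish there when $y=e$.

\begin{proposition}\label{pro:models}
Let $\mu$ be a nondegenerate probability measure.
\begin{enumerate}
\item On $J\times\R^q$, the operator $\cL^\Omega+\Delta_w-w\cdot\nabla_w$ is spectral for $\mu$ if and only if all $\alpha_j>-1$ and $\mu$ is proportional to \eqref{unbounded}.
\item On $\{\tr x=1\}$, the operator $\cL^K$ is spectral for $\mu$ if and only if all $\alpha_j>-1$ and $\mu$ is proportional to \eqref{bounded}. Its eigenvalues are
\begin{equation}\label{eigenvalues}
\lambda_n=-n\Big(n+d+\sum_jr_j\alpha_j\Big).
\end{equation}
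\end{enumerate}
\begin{proof}
Both operators have coefficients of the form required in Proposition~\ref{pro:Pearson}, so only the Pearson equations are at issue.
For $\cL^K$ we have $\kappa=1$ and $\beta=\nu(e)=d+1+\sum_jr_j\alpha_j$, which gives \eqref{eigenvalues}.

In case (1), the Pearson equation expresses each moment of order $n+1$ as a combination of lower moments, with coefficients whose absolute values add up to $O(n+1)$.
If it holds, the moments of order $n$ are therefore $O(C^nn!)$, and
\[
F(\theta,\eta):=\int\exp(t_\theta(x)+\eta\cdot w)\dd\mu
\]
is finite and analytic near the origin.
For any measure with such an $F$, comparing Taylor coefficients shows that the Pearson equation is equivalent to
\[
\partial_{y\circ(e-\theta)}F=\nu(y)F\quad(y\in J),\qquad\nabla_\eta F=\eta F,
\]
where the first derivative is taken with respect to $\theta$.
The map $T_{e-\theta}$ is invertible for small $\theta$, so this system has at most one solution with $F(0,0)=1$.
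By (J2), that solution is
\[
F(\theta,\eta)=\exp(\norm{\eta}^2/2)\prod_j\det(e_j-\theta_j)^{-\nu_j}.
\]
By analyticity of the Fourier transforms, $\mu$ has this $F$ exactly when it is the product of the standard Gaussian and the distributions $\exp(-\tr x_j)R_{\nu_j}$.
Since $\mu$ is positive and nondegenerate, (J3) gives (1).

In case (2), let $\tilde\mu$ be the law on $J$ of $\varrho x$, where $x$ has law $\mu$ and $\varrho$ is an independent variable with density proportional to $\varrho^{\nu(e)-1}\exp(-\varrho)$ on $(0,\infty)$.
The measure $\tilde\mu$ is nondegenerate.
Let $u$ be a homogeneous polynomial of degree $n$ on $J$.
Then $\int u\dd\tilde\mu=(\nu(e))_n\int u\dd\mu$, where $(\cdot)_n$ is the rising factorial.
Moreover, $\Gamma^\Omega(t_y,u)$ is homogeneous of degree $n$, and $\Gamma^K(t_y,u)=\Gamma^\Omega(t_y,u)-n\,t_yu$ on the hyperplane.
The Pearson equation of $\cL^K$ thus reads
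\[
(\nu(e)+n)\int t_yu\dd\mu=\int\left(\Gamma^\Omega(t_y,u)+\nu(y)u\right)\dd\mu.
\]
Multiplied by $(\nu(e))_n$, this is the Pearson equation of $\cL^\Omega$ for $\tilde\mu$.
By (1), it holds exactly when all $\alpha_j>-1$ and $\tilde\mu$ is proportional to $W^J_\alpha\exp(-\tr x)\dd x$ on $\Omega_J$.
As $W^J_\alpha$ is homogeneous of degree $\nu(e)-\dim J$, this says that $\mu$ is proportional to \eqref{bounded}.
\end{proof}
\end{proposition}

We now start from an arbitrary operator of order two and construct the algebra.

\begin{lemma}\label{lem:algebra}
Let $\mu$ be a nondegenerate probability measure on $\R^d$ with mean zero and identity covariance, and let \eqref{second-order} be spectral for $\mu$.
Then, after multiplying $\cL$ by a constant, there are $\kappa\geq0$ and a commutative bilinear product $*$ on $\R^d$ such that
\begin{equation}\label{normal-form}
\cL\ell_a=-\ell_a,\qquad\Gamma(\ell_a,\ell_b)=(1+\kappa)\,a\cdot b+\ell_{a*b}-\kappa\,\ell_a\ell_b.
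\end{equation}
The trilinear form $(a*b)\cdot c$ is symmetric.
Moreover, the linear maps
\[
R_{a,b}\,c:=a*(b*c)-b*(a*c)+\kappa(1+\kappa)\big((b\cdot c)\,a-(a\cdot c)\,b\big)
\]
satisfy
\begin{equation}\label{cubic}
(\forall\,a,b,c\in\R^d)\quad(R_{a,b}\,c)\cdot(c*c)=0.
\end{equation}
\begin{proof}
As $\ell_a\in\cV_1$, we have $\cL\ell_a=-\beta\ell_a$.
Suppose that $\beta=0$, so that $\int\Gamma(\ell_a,u)\dd\mu=0$ for all $u\in\Pi^d$.
Taking $u=\ell_b\ell_c$ shows that $\int\Gamma(\ell_a,\ell_b)\ell_c\dd\mu$ is antisymmetric in $(b,c)$.
It is also symmetric in $(a,b)$, so it vanishes.
Taking $u=\ell_a$ and $u=\ell_a^3$ as well, we find that $\Gamma(\ell_a,\ell_a)$ is orthogonal to $\Pi^d_1+\R\ell_a^2$, a space to which it belongs.
Hence $\Gamma=0$ and $\cL=0$, which is excluded.

We may therefore assume that $\beta=1$.
In terms of the vector fields $X_a:=\Gamma(\ell_a,\cdot)$, the Pearson equation is
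\begin{equation}\label{Stein}
\int X_au\dd\mu=\int\ell_au\dd\mu.
\end{equation}
Define $*$ through the linear part of $\Gamma(\ell_a,\ell_b)$.
The choice $u=\ell_b$ fixes the constant part and gives \eqref{normal-form}.
The choice $u=\ell_b\ell_c$ gives
\begin{equation}\label{third}
(1+2\kappa)\int\ell_a\ell_b\ell_c\dd\mu=(a*b)\cdot c+(a*c)\cdot b.
\end{equation}
The right-hand side is therefore symmetric in $(a,b,c)$.
So is its sum with $(b*c)\cdot a$, and hence so is $(b*c)\cdot a$.

A maximizer $a$ of $(a*a)\cdot a$ on the unit sphere then satisfies $a*a=\gamma a$ for some $\gamma\in\R$.
By \eqref{Stein}, applied to polynomials in $\ell_a$, the law of $\ell_a$ meets the hypotheses of Proposition~\ref{pro:marginal}.
Thus $\kappa\geq0$.

Using \eqref{Stein} twice,
\[
\int X_aX_bu\dd\mu=\int\ell_a\,X_bu\dd\mu=\int\big(\ell_a\ell_b-\Gamma(\ell_a,\ell_b)\big)u\dd\mu.
\]
This is symmetric in $(a,b)$, so $\int[X_a,X_b]u\dd\mu=0$.
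On the other hand, \eqref{normal-form} gives
\begin{multline*}
X_aX_b\ell_c=\ell_{a*(b*c)}-\kappa(1+\kappa)(a\cdot c)\,\ell_b\\
+\Big[(1+\kappa)\,a\cdot(b*c)-\kappa(\ell_a\ell_{b*c}+\ell_b\ell_{a*c})-\kappa\,\ell_c\,\Gamma(\ell_a,\ell_b)+\kappa^2\ell_a\ell_b\ell_c\Big].
\end{multline*}
The bracket is symmetric in $(a,b)$, so $[X_a,X_b]\ell_c=\ell_{R_{a,b}c}$.
Since $[X_a,X_b]$ is a vector field, the choice $u=\ell_c^3$ yields $\int\ell_c^2\,\ell_{R_{a,b}c}\dd\mu=0$.
By \eqref{third}, this is \eqref{cubic}.
\end{proof}
\end{lemma}

\begin{thm}\label{thm:two}
Let $d\in\N$.
A nondegenerate measure on $\R^d$ has a spectral operator of order two if and only if it is equivalent to one of the measures \eqref{models}.
In suitable affine coordinates, and up to a factor and an additive constant, any such operator is the corresponding one of Proposition~\ref{pro:models}.
\begin{proof}
The model measures have such operators by Proposition~\ref{pro:models}.
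For the converse, we subtract a constant from the operator and normalize the measure and the coordinates so that Lemma~\ref{lem:algebra} applies.

In any commutative algebra with an associative inner product $\langle\cdot,\cdot\rangle$, and with $y^2:=y\circ y$,
\begin{equation}\label{pairs}
\langle[T_y,T_{y^2}]a,b\rangle=\langle y^2\circ a,y\circ b\rangle-\langle y\circ a,y^2\circ b\rangle=\langle[T_a,T_b]y,y^2\rangle.
\end{equation}
Such an algebra is thus a Jordan algebra as soon as the last expression vanishes identically.

\emph{The case $\kappa>0$.}
Put $\omega:=\kappa(1+\kappa)$ and $J:=\R^d\oplus\R e$.
Give $J$ the commutative product with unit $e$ such that
\[
a\circ b:=a*b+\omega\,(a\cdot b)\,e\qquad(a,b\in\R^d).
\]
The inner product $\langle a+se,b+s'e\rangle:=a\cdot b+ss'/\omega$ is associative.
For $a,b\in\R^d$, the skew operator $[T_a,T_b]$ annihilates $e$ and equals $R_{a,b}$ on $\R^d$.
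If $y=c+se$, then $y^2\in c*c+2sc+\R e$, so \eqref{pairs} vanishes by \eqref{cubic}.
It also vanishes if $a$ or $b$ is $e$.
Hence $J$ is a Euclidean Jordan algebra.

Identify $\R^d$ with the trace-one hyperplane of $J$ through the affine bijection for which $t_{a+se}=\kappa\ell_a+s$.
By \eqref{normal-form}, the operator $\kappa^{-1}\cL$ satisfies \eqref{LK} with $\nu(a+se):=s/\kappa$.
As $\nu(y\circ z)=(1+\kappa)\langle y,z\rangle$, (J2) shows that $\nu(y)=\sum_j\nu_j\tr y_j$ with all $\nu_j>0$.
Part (2) of Proposition~\ref{pro:models} now applies.

\emph{The case $\kappa=0$.}
By \eqref{cubic} and \eqref{pairs}, $(\R^d,*)$ is a Jordan algebra.
Let $U:=\{a\mid T_a=0\}$ and $J:=U^\perp$.
All products lie in $J$, so $J$ is a subalgebra.
Every Jordan algebra is power-associative and satisfies $T_{a^3}=3T_{a^2}T_a-2T_a^3$ \cite[Sec.~II.1]{FK}.
If $a\in J$ and $a*a=0$, then $T_a^3=0$; since $T_a$ is symmetric, $T_a=0$ and $a=0$.
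So $J$ has no nonzero nilpotent elements.
Unless it is $\{0\}$, it is therefore semisimple and has a unit $e$ \cite[Ch.~IV]{Schafer}, which makes it a Euclidean Jordan algebra.

Take affine coordinates $(x,w)\in J\times U$ in which $t_y=\ell_y+e\cdot y$ for $y\in J$ and $w$ is the orthogonal projection onto $U$.
Then \eqref{normal-form} says that $\cL=\cL^\Omega+\Delta_w-w\cdot\nabla_w$ with $\nu(y):=e\cdot y$.
As $\nu(y*z)=y\cdot z$ on $J$, the functional $\nu$ again has the required form, and part (1) of Proposition~\ref{pro:models} applies.
\end{proof}
\end{thm}

For a spin factor the rank is $2$ and, on the trace-one hyperplane, $\det$ is a multiple of $1-\norm{x}^2$ in suitable coordinates.
Thus \eqref{eigenvalues} reproduces, up to sign, the eigenvalues $n(n+d+2\alpha)$ of the ball.
For $d=2$ the theorem returns the five positive families of \cite{KS}.

\section{Operators of arbitrary order}\label{sec:higher}

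Throughout this section $P$ is a spectral operator of order $m=2l$, and $f$ is as in Proposition~\ref{pro:basic}.
When $d=1$ we also allow $\int\cdot\dd\mu$ to be replaced by a \emph{quasi-definite} functional $\tau$.
This means a real linear functional on $\Pi^1$ such that $\tau(uv)$ is a nondegenerate bilinear form on each $\Pi^1_n$.
The definition of $\cV_n$ and Proposition~\ref{pro:basic}, with its proof, are unchanged.

Let $\cD$ be the algebra of differential operators with polynomial coefficients.
It is a Noetherian domain, so it has a division ring of fractions $\cF$.
For $\sigma>-1$, give each $x_i$ the weight $\sigma$ and each $\xi_i$ the weight $1$.
The \emph{$\sigma$-weight} of a nonzero operator is the largest weight of a monomial in its symbol, and its \emph{$\sigma$-leading form} is the sum of the terms of that weight.
As $1+\sigma>0$, weights add and leading forms multiply under composition.
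Both notions therefore extend to $\cF$, where leading forms are rational functions of $(x,\xi)$.
The weight of a sum is at most the larger of the weights, and adding an element of smaller weight does not change the leading form.
For $\sigma=0$ we recover the order and the principal symbol.

Let $N$ be the operator on $\Pi^d$ that acts as $n$ on $\cV_n$, so that $P=f(N)$.
We first place $N$ and $\cF$ in a common division ring.
Let $\cD_k$ be the span of the $x^\beta\partial^\gamma$ with $\abs{\beta}-\abs{\gamma}=k$, and let
\[
\cR_k:=\{A\,\phi(E)^{-1}\mid A\in\cD_k,\ 0\neq\phi\in\R[t]\}\subseteq\cF.
\]
As $\phi(E)A=A\,\phi(E+k)$ for $A\in\cD_k$, these are vector spaces with $\cR_j\cR_k\subseteq\cR_{j+k}$.
An element of $\cR_k$ acts on the homogeneous polynomials of all sufficiently high degrees.
It is determined by that action, because sums of such polynomials have arbitrary jets at points other than the origin.

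Let $\cE$ consist of the linear maps $T$ on $\Pi^d$ such that $T_k=0$ for large $k$ and each $T_k$ agrees with some $\widehat T_k\in\cR_k$ in all degrees above a threshold, which may depend on $k$.
Each component of a product of two such maps is a finite sum of products of components.
So $\cE$ is an algebra containing $\cD$, and
\begin{equation}\label{hat}
T\mapsto\sum_k\widehat T_k\,\varepsilon^{-k}
\end{equation}
is a homomorphism from $\cE$ into the division ring $\cG:=\cF((\varepsilon))$ of formal Laurent series in a central variable.
It is injective on $\cD$, so it extends to an embedding of $\cF$ into $\cG$.
\emph{From now on we regard $\cF$ as a subring of $\cG$ through this embedding}, and not as the ring of constant series.

The operator $N$ belongs to $\cE$.
Indeed, $N_k=0$ for $k>0$ and $N_0=E$.
For $k<0$, the relation $NP=PN$ gives
\[
N_k\,\big(f(E)-f(E+k)\big)=\sum_{k<j\leq0}[P_{k-j},N_j],
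\]
and the claim follows by descending induction, because $f(t)-f(t+k)$ is a nonzero polynomial.

Write $x$ for multiplication by $x_1$.
By orthogonality, $x=x^++x^0+x^-$, where $x^\pm\cV_n\subseteq\cV_{n\pm1}$ and $x^0\cV_n\subseteq\cV_n$.
Thus
\begin{equation}\label{ladder}
Nx^\pm=x^\pm(N\pm1),\quad[N,x]=x^+-x^-,\quad[N,[N,x]]=x^++x^-,
\end{equation}
and $x^\pm,x^0\in\cE$.
The map $x^-x^+$ is injective on each $\cV_n$.
For a measure this follows from $\int u\,x^-x^+u\dd\mu=\int(x^+u)^2\dd\mu>0$ for nonzero $u\in\cV_n$.
For a quasi-definite functional in one variable, the same expression is nonzero.
Hence $(x^-x^+)_0$ is injective in every degree, and the images of $x^\pm$ under \eqref{hat} are nonzero.

In the next two lemmas, $N$, $x^\pm$ and $x^0$ stand for their images in $\cG$.
For a nonzero polynomial $\phi$, the series $\phi(N)$ starts with $\phi(E)\neq0$.
So $\psi(N)\in\cG$ is defined for every rational function $\psi$.

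\begin{lemma}\label{lem:fraction}
There is an element $L\in\cF$, equal either to $N$ or to $(N+c)^2$ for some $c\in\R$, such that $P=h(L)$ for a polynomial $h$.
Moreover, every rational function of $N$ that belongs to $\cF$ is a rational function of $L$.
\begin{proof}
The set $\mathbb K:=\{\psi\in\R(t)\mid\psi(N)\in\cF\}$ is a field containing $f$.
Let $\phi\in\mathbb K$ be a nonconstant polynomial.
The elements $\delta_\pm:=\phi(N\pm1)-\phi(N)$ are nonzero, distinct and commute with each other.
Define $A_j\in\cF$ by $A_0:=x$ and $A_{j+1}:=[\phi(N),A_j]$.
By \eqref{ladder},
\[
A_j=x^+\delta_+^j+x^-\delta_-^j\quad(j\geq1),\qquad x^\pm\delta_\pm=-\delta_\mp x^\pm.
\]
It follows that
\[
\mathsf A:=\begin{pmatrix}A_1&A_2\\A_2&A_3\end{pmatrix}
=\begin{pmatrix}1&1\\-\delta_-&-\delta_+\end{pmatrix}
\begin{pmatrix}x^+\delta_+&0\\0&x^-\delta_-\end{pmatrix}
\begin{pmatrix}1&\delta_+\\1&\delta_-\end{pmatrix}
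\]
and
\[
\mathsf A\begin{pmatrix}-\delta_+\delta_-\\\delta_++\delta_-\end{pmatrix}=\begin{pmatrix}A_3\\A_4\end{pmatrix}.
\]
The three factors of $\mathsf A$ are invertible over $\cG$.
So $\mathsf A$ has trivial kernel, and is therefore invertible over the division ring $\cF$ to which its entries belong.
Consequently $\delta_++\delta_-\in\cF$; that is,
\[
\phi(t+1)-2\phi(t)+\phi(t-1)\in\mathbb K.
\]
This operation lowers the degree by exactly two when $\deg\phi\geq2$.
Hence $\mathbb K$ contains a polynomial of degree one or two.

If $t\in\mathbb K$, take $L=N$.
Otherwise, $\lambda:=(t+c)^2\in\mathbb K$ for some $c$.
As $\R(t)$ has degree two over $\R(\lambda)$, we get $\mathbb K=\R(\lambda)$, and we take $L=\lambda(N)$.
Writing $f=h(\lambda)+t\,h_1(\lambda)$ with polynomials $h$ and $h_1$, the condition $t\notin\mathbb K$ forces $h_1=0$.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem:power}
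Suppose that $\mu$ has compact support or that $d=1$.
Then $L$ has order $1$ or $2$.
Consequently, whenever the $\sigma$-weight of $P$ is positive, its $\sigma$-leading form is a constant times the $l$-th power of a polynomial.
In the case of compact support, moreover, $m=\deg f$.
\begin{proof}
Let $k$ be the order of $L$.
As $P=h(L)$ has positive order, $k\geq1$ and $m=k\deg h$.

\emph{Compact support.}
Choose $\xi$ such that $p_m(\cdot,\xi)\neq0$ and $\abs{\ell_\xi}\leq1$ on the support of $\mu$.
For $n\in\N$, let $u_n$ be the Taylor polynomial of degree $4n$ of $\exp(\mathrm in\ell_\xi)$ at the origin.
By Stirling's formula, the difference between these two functions tends to zero uniformly on the support, together with its derivatives up to order $m$.
Hence, in the norm of $\mathrm L^2(\mu)$,
\[
\norm{Pu_n}=n^m\norm{p_m(\cdot,\xi)}+O(n^{m-1}).
\]
On the other hand, $\norm{Pu_n}\leq\max_{j\leq4n}\abs{f(j)}\,\norm{u_n}=O(n^{\deg f})$.
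Thus $m\leq\deg f$, and equality holds by Proposition~\ref{pro:basic}.
As $\deg f$ is either $\deg h$ or $2\deg h$, we get $k\leq2$.

\emph{One variable.}
Consider the ring of Laurent series $\sum_jS_j\varepsilon^{-j}$ with $S_j\in\cR_j$.
It contains $x^\pm$, $x^0$ and all rational functions of $N$.
If a nonzero element of it commutes with $N$, its nonzero coefficient of largest index $j$ commutes with $E$, so $j=0$.
For $d=1$ that coefficient is $\psi(E)$ for a rational function $\psi$.
Subtracting $\psi(N)$ and repeating the argument shows that the element equals $\psi(N)$.
Hence
\[
B:=x^0\qquad\text{and}\qquad C:=2(x^+x^-+x^-x^+)
\]
are rational functions of $N$.
With $y:=x-B=x^++x^-$, \eqref{ladder} gives
\begin{equation}\label{Casimir}
y^2-[N,x]^2=C.
\end{equation}

We use two facts about orders.
First, by Lemma~\ref{lem:fraction}, the order of a nonzero rational function of $N$ that lies in $\cF$ is a multiple of $k$.
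Second, $\cF$ embeds in the formal pseudodifferential operators $\R(x)((\partial^{-1}))$.
So the order of a commutator is less than the sum of the orders, and $w:=[L,x]$ has order exactly $k-1$.
Suppose now that $k\geq3$.

If $L=N$, then $B=x-[L,w]$ has order at most $2k-2$, and hence at most $k$.
By \eqref{Casimir},
\[
w^2+xB+Bx-x^2=B^2-C.
\]
The left-hand side has order exactly $2k-2$, which is not a multiple of $k$.
This is a contradiction.

If $L=M^2$ with $M:=N+c$, then $w=x^+(2M+1)+x^-(1-2M)$.
From \eqref{ladder} we obtain
\[
[L,w]-2(Lx+xL)+x=(1-4L)B,
\]
as well as $w-y=2[N,x]M$ and $w+y=2M[N,x]$.
By the displayed identity, $B$ lies in $\cF$ and has order at most $k-2$, and hence at most $0$.
So $y$ has order at most $0$.
By the other two identities, \eqref{Casimir} becomes
\[
y^2-\tfrac14(w-y)L^{-1}(w+y)=C.
\]
The left-hand side lies in $\cF$ and has order exactly $k-2$, which again is not a multiple of $k$.

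In all cases $k\leq2$, so $\deg h$ is $l$ or $2l$.
If $P=h(L)$ has positive $\sigma$-weight, so does $L$.
The leading form of $P$ is then a constant times that of $L$ raised to the power $\deg h$.
Finally, a rational function whose $l$-th power is a polynomial is itself a polynomial.
\end{proof}
\end{lemma}

We can now prove our main result in several variables.

\begin{thm}\label{thm:compact}
Let $d\geq2$ and let $\mu$ be a nondegenerate measure on $\R^d$ with compact support.
Then $\mu$ has a spectral operator, of any order, if and only if it is equivalent to a measure \eqref{bounded}.
In that case its spectral operators are the nonconstant polynomials in $\cL^K$.
\begin{proof}
By Proposition~\ref{pro:models}, the nonconstant polynomials in $\cL^K$ are spectral for \eqref{bounded}.
Conversely, let $P$ be spectral for $\mu$, scaled so that $f$ is monic.
By Lemma~\ref{lem:power} with $\sigma=0$ and Proposition~\ref{pro:basic}, we have $p_m=g^l$, where
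\[
g(x,\xi)=\sum_{i,j}g_{ij}(x)\xi_i\xi_j,\qquad g_{ij}=g_{ji},\qquad g_{ij}-x_ix_j\in\Pi^d_1.
\]
Put $g_\xi:=g(\cdot,\xi)$ and $X_\xi:=\sum_{i,j}g_{ij}\xi_i\partial_j$.

\emph{Step 1: the first-order coefficients.}
Equation \eqref{high-Pearson} reads
\[
\int\left(l\,g_\xi^{l-1}X_\xi u+p_{m-1}(\cdot,\xi)\,u\right)\dd\mu=0.
\]
As the support is compact, this extends to all $u\in\mathrm C^1(\R^d)$.
For $\xi\neq0$ and $\phi\in\mathrm C^1_{\mathrm c}(\{g_\xi\neq0\})$, the choice $u=\phi\,g_\xi^{1-l}$ gives
\begin{equation}\label{local-Pearson}
\int(X_\xi\phi+b_\xi\phi)\dd\mu=0,\qquad b_\xi:=\frac{p_{m-1}(\cdot,\xi)}{l\,g_\xi^{l-1}}-(l-1)\frac{X_\xi g_\xi}{g_\xi}.
\end{equation}
Clearly $b_{t\xi}=t\,b_\xi$ for $t\neq0$.

Let $\xi$ and $\eta$ be linearly independent and put $G:=g_\xi g_\eta g_{\xi+\eta}$.
By \eqref{local-Pearson}, $b_{\xi+\eta}-b_\xi-b_\eta$ vanishes $\mu$-almost everywhere on $\{G\neq0\}$.
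Its product with $G^l$ is then a polynomial that vanishes $\mu$-almost everywhere.
By nondegeneracy,
\begin{equation}\label{additive}
b_\xi=b_{\xi+\eta}-b_\eta.
\end{equation}
The polynomials $g_\xi$ and $g_\eta g_{\xi+\eta}$ are coprime, because their top-degree parts $\ell_\xi^2$ and $\ell_\eta^2\ell_{\xi+\eta}^2$ are.
Comparing denominators in \eqref{additive} shows that $b_\xi$ is a polynomial.
As $d\geq2$, this applies to every $\xi\neq0$.
Hence $b_\xi=\sum_ib_i\xi_i$ with $b_i\in\Pi^d$.

The part of degree $m-1$ of $p_{m-1}(\cdot,\xi)$ is a fixed multiple of $\ell_\xi^{m-1}$, and the top-degree part of $X_\xi g_\xi$ is $2\ell_\xi^3$.
So there is a constant $\beta$, independent of $\xi$, such that $b_\xi(tx)/t\to-\beta\,\ell_\xi(x)$ as $t\to\infty$ whenever $\ell_\xi(x)\neq0$.
Thus each $b_i+\beta x_i$ is constant.
Let $\cL$ be the operator \eqref{second-order} with these $g_{ij}$ and $b_i$.

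\emph{Step 2: $\mu$ is a model measure plus finitely many atoms.}
Let $Z$ be the set of common zeros of the $g_{ij}$.
On $Z$, every $x_ix_j$, and hence every polynomial, agrees with an affine function.
So $Z$ has at most $d+1$ points.
At a point $x\notin Z$, the vectors $\xi$ with $g_\xi(x)\neq0$ span $\R^d$.
By linearity in $\xi$ and a partition of unity, the identity in \eqref{local-Pearson} holds for all $\xi$ and all $\phi\in\mathrm C^1_{\mathrm c}(\R^d\setminus Z)$.

Let $\chi_\delta$ be a cutoff that equals $0$ within distance $\delta$ of $Z$, equals $1$ beyond distance $2\delta$, and has gradient $O(1/\delta)$.
The $g_{ij}$ are $O(\delta)$ on the support of that gradient.
So $X_\xi\chi_\delta$ is uniformly bounded, and it tends to zero pointwise as $\delta\to0$.
Take $\phi$ equal to $\chi_\delta u$ near the support of $\mu$, with $u\in\Pi^d$.
By dominated convergence, the restriction $\mu'$ of $\mu$ to $\R^d\setminus Z$ satisfies the Pearson equation of $\cL$.
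This restriction is nondegenerate and compactly supported.
By Proposition~\ref{pro:Pearson} and Theorem~\ref{thm:two}, it is equivalent to a measure \eqref{bounded}, and $\cL$ is a multiple of $\cL^K$.
In particular, the eigenvalues of $\cL$ on the spaces $\cV_n':=\cV_n(\mu')$ are distinct.

\emph{Step 3: there are no atoms.}
An element of $\cV'_n$ that vanishes on $Z$ also belongs to $\cV_n$, so it is annihilated by $[P,\cL]$.
The kernel of $[P,\cL]$ in $\Pi^d_n$ thus has codimension $O(n)$.
However, the kernel in $\Pi^d_n$ of a nonzero differential operator has dimension $O(n^{d-1})$.
Indeed, a polynomial solution is determined by its Cauchy data on a hyperplane that is noncharacteristic at some point.
Since $d\geq2$ and $\dim\Pi^d_n$ grows like $n^d$, we conclude that $[P,\cL]=0$.

So $P$ preserves each $\cV'_n$ and, by comparing top-degree parts, acts on it as $f(n)$.
For large $n$, the value $f(n)$ is not taken at any other nonnegative integer, whence $\cV_n'=\ker(P-f(n))=\cV_n$.
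Suppose that $\mu(\{z\})>0$ for some $z\in Z$.
Let $v$ be a polynomial equal to $1$ at $z$ and to $0$ on the rest of $Z$.
For large $n$ and $u\in\cV'_n$,
\[
\mu(\{z\})\,u(z)=\int uv\dd\mu-\int uv\dd\mu'=0.
\]
Evaluation at $z$ therefore annihilates all but finitely many $\cV'_n$.
So there is $\Theta\in\Pi^d$ with $u(z)=\int u\,\Theta\dd\mu'$ for all $u\in\Pi^d$.
The choice $u=\norm{x-z}^2\Theta$ gives $\Theta=0$, which contradicts the choice $u=1$.
Hence $\mu=\mu'$.

\emph{Step 4: the operators.}
The eigenvalues \eqref{eigenvalues} are an affine function of $(n+c)^2$ for some $c$.
Write $f(n)=h_0((n+c)^2)+(n+c)\,h_1((n+c)^2)$.
If $h_1\neq0$, subtracting from $P$ a polynomial in $\cL^K$ leaves a spectral operator whose eigenvalue polynomial has odd degree.
By Lemma~\ref{lem:power} its order is odd, contrary to Proposition~\ref{pro:basic}.
\end{proof}
\end{thm}

In one variable, the coprimality argument of Step~1 is not available.
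We replace it by using the leading forms with $\sigma\neq0$.

\begin{thm}\label{thm:one}
Let $d=1$ and let $P$ be a spectral operator of order $2l$ for a quasi-definite functional $\tau$.
Then, up to a constant factor,
\[
P=a^l\,\partial^{2l}+l\,a^{l-1}b\,\partial^{2l-1}+\dotsb
\]
for real polynomials $a\neq0$ and $b$ with $\deg a\leq2$ and $\deg b\leq1$.
Moreover,
\begin{equation}\label{one-Pearson}
(\forall\,u\in\Pi^1)\quad\tau\big(a^{l-1}(au'+bu)\big)=0.
\end{equation}
\begin{proof}
By Lemma~\ref{lem:power} with $\sigma=0$, we may assume that the leading coefficient is $a^l$.
Its degree is at most $2l$, so $\deg a\leq2$.
Let $c$ be the coefficient of $\partial^{2l-1}$.

We first show that $a^{l-1}$ divides $c$.
Let $z\in\mathbb C$ be a zero of $a$ of multiplicity $j\in\{1,2\}$.
The relation $P=h(L)$, and with it the conclusion of Lemma~\ref{lem:power}, persists under complexification and translation.
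So we may take $z=0$.
For all $\sigma>-1$, the monomial $x^{jl}\xi^{2l}$ has positive weight, and hence so does $P$.
For small $\sigma<0$, that monomial is the only one in the leading form.

Suppose that $c$ vanishes at $0$ to an order $i<j(l-1)$.
Then $x^i\xi^{2l-1}$ has the same weight as $x^{jl}\xi^{2l}$ at $\sigma=-1/(jl-i)\geq-1/(j+1)$.
So, as $\sigma$ decreases from $0$, there is a first value $\sigma\geq-1/(j+1)$ at which the leading form contains both $x^{jl}\xi^{2l}$ and another monomial.
This form is a multiple of $Q^l$, where the polynomial $Q$ is homogeneous for the weight, of degree two in $\xi$, and contains $x^j\xi^2$.
The only other monomials that could occur in $Q$ are
\begin{equation}\label{monomials}
x^{j+1/\sigma}\xi\qquad\text{and}\qquad x^{j+2/\sigma}.
\end{equation}
Both have a negative exponent of $x$.
So $Q$ is a monomial, which is a contradiction.
Thus $c=l\,a^{l-1}b$ for a polynomial $b$.

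If $\deg a=2$, then $\deg b\leq1$ because $\deg c\leq2l-1$.
Suppose that $j:=\deg a\leq1$ and $\deg b\geq2$.
For small $\sigma>0$, the leading form is a multiple of $x^{jl}\xi^{2l}$.
As $\sigma$ increases, another monomial first joins it at some $\sigma\leq1/(\deg b-j)\leq1/(2-j)$.
The corresponding $Q$ contains at least one of the monomials \eqref{monomials}, and now both have higher degree in $x$ than in $\xi$.
The $l$-th power of the monomial of $Q$ of lowest degree in $\xi$ occurs in the symbol of $P$.
This contradicts part (1) of Proposition~\ref{pro:basic}.
So $\deg b\leq1$ in all cases.
Finally, \eqref{one-Pearson} is \eqref{high-Pearson}.
\end{proof}
\end{thm}

\begin{corollary}\label{cor:Magnus}
A nondegenerate measure on $\R$ has a spectral operator if and only if it is equivalent to one of the following, where $\alpha,\beta>-1$ and the masses $M$ and $M_\pm$ are nonnegative:
\begin{enumerate}
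\item $\exp(-x^2/2)\dd x$ on $\R$;
\item $x^\alpha\exp(-x)\dd x+M\delta_0$ on $[0,\infty)$, with $\alpha\in\N_0$ if $M>0$;
\item $(1-x)^\alpha(1+x)^\beta\dd x+M_+\delta_1+M_-\delta_{-1}$ on $[-1,1]$, with $\alpha\in\N_0$ if $M_+>0$ and $\beta\in\N_0$ if $M_->0$.
\end{enumerate}
\begin{proof}
The orthogonal polynomials of each listed measure are eigenfunctions of a differential operator of finite order.
This is classical when there are no masses, and is proved in \cite{KK91,KK00} otherwise.

Conversely, let $P$ be spectral for $\mu$.
Substituting $a^{l+1}u$ for $u$ in \eqref{one-Pearson} shows that the nondegenerate measure $a^{2l}\mu$ satisfies the Pearson equation of $a\,\partial^2+(b+(l+1)a')\,\partial$.
By Theorem~\ref{thm:two}, in a suitable affine coordinate, $a^{2l}\mu$ is a Hermite, Laguerre or Jacobi measure and $a$ is a multiple of $1$, $x$ or $1-x^2$, respectively.
Dividing by $a^{2l}$ away from the zeros of $a$, we find that $\mu$ has one of the listed forms.
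The exponents exceed $-1$ because $\mu$ is finite.

It remains to check the integrality conditions (compare \cite{KLY}).
Let $P^{\mathsf t}$ be the formal transpose of $P$.
The distribution $P^{\mathsf t}\mu-f(0)\mu$ annihilates all polynomials and its Fourier transform is analytic in a strip, so it is zero.
Suppose that an endpoint, which we move to $0$, has positive mass $M$ and a noninteger exponent $\alpha$.
Near $0$ we then have $\mu=x_+^\alpha\psi+M\delta_0$ with $\psi$ analytic.
As $\alpha$ is not an integer, $(P^{\mathsf t}-f(0))(x_+^\alpha\psi)$ is the product of the distribution $x_+^{\alpha-2l}$ and an analytic function.
It vanishes for small $x>0$, so it vanishes near $0$.
Therefore $(P^{\mathsf t}-f(0))\delta_0=0$; that is, $(f(n)-f(0))\,u(0)=0$ for all $u\in\cV_n$.
This is impossible for large $n$, because the zeros of orthogonal polynomials lie in the interior of the convex hull of the support.
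\end{proof}
\end{corollary}

\section{Miscellaneous results and conclusion}\label{sec:misc}

\subsection{Sobolev orthogonal polynomials}
Let $\cV^1_n$ be the space of orthogonal polynomials of degree $n$ for the inner product
\[
(u,v)\mapsto\int\nabla u\cdot\nabla v\dd\mu+\int u\dd\mu\int v\dd\mu.
\]
For the weights $(1-\norm{x}^2)^\alpha$ on the ball, \cite[Prop.~3.10]{Figueroa} states that
\begin{equation}\label{Hahn}
(\forall\,n\in\N_0)\ (\forall\,i\in\{1,\dots,d\})\quad\partial_i\cV^1_{n+1}\subseteq\cV_n.
\end{equation}
The Sobolev Sturm--Liouville problems of that work, and its commutation of differentiation with projection, rest on this inclusion.
The next theorem does not assume the existence of a spectral operator.
Its proof uses a moment version of Eaton's characterization of spherical laws \cite{Eaton}.

\begin{thm}\label{thm:Sobolev}
Let $d\geq2$.
A nondegenerate measure on $\R^d$ satisfies \eqref{Hahn} if and only if it is equivalent to the Gaussian or to $(1-\norm{x}^2)^\alpha\dd x$ on the unit ball for some $\alpha>-1$.
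\begin{proof}
We claim that \eqref{Hahn} is equivalent to the following property, which is invariant under equivalence of measures:
\begin{enumerate}
\item[(R)] For all $a\neq0$ and $n\in\N_0$, the space $\cV_n$ contains a polynomial in $\ell_a$ of degree $n$.
\end{enumerate}
Assume \eqref{Hahn} and let $u\in\cV^1_{n+1}$ have top-degree part $\ell_a^{n+1}$.
If $b\perp a$, then $b\cdot\nabla u\in\cV_n\cap\Pi^d_{n-1}=\{0\}$.
So $u$ is a polynomial in $\ell_a$, and $a\cdot\nabla u$ is as required in (R).
Conversely, if $v'(\ell_a)\in\cV_n$ has degree $n$ and $v(\ell_a)$ has mean zero, then $v(\ell_a)\in\cV^1_{n+1}$.
Under (R), these polynomials span $\cV^1_{n+1}$, because the powers $\ell_a^{n+1}$ span the homogeneous polynomials of degree $n+1$.
This proves the claim.
The Gaussian has property (R) by virtue of the Hermite polynomials, and the weights on the ball have it by the result just quoted.

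Now let $\mu$ satisfy (R), normalized to be a probability measure with mean zero and identity covariance.
Let $a$ and $b$ be orthonormal.
Then $\ell_b$ is orthogonal to all the polynomials in $\ell_a$ provided by (R), so $\int\ell_b\ell_a^n\dd\mu=0$ for all $n$.
This says that $m_n:=\int\ell_a^n\dd\mu$ has zero derivative along the unit sphere.
Hence $m_n$ does not depend on $a$, and it vanishes for odd $n$.
Comparing the coefficients of $s^2$ in $\int(\ell_a+s\ell_b)^{n+2}\dd\mu=m_{n+2}(1+s^2)^{(n+2)/2}$ gives
\[
m_{n+2}=(n+1)\int\ell_b^2\,\ell_a^n\dd\mu.
\]
By (R), in the last integral we may replace $\ell_b^2$ with its orthogonal projection $Q(\ell_a)$ onto the span of $1$, $\ell_a$ and $\ell_a^2$.
This projection is even and has mean one, so $Q(t)=1+\kappa-\kappa t^2$ for some $\kappa$.
Thus the law of $\ell_a$ satisfies the hypotheses of Proposition~\ref{pro:marginal}.
It follows that $\kappa\geq0$ and that $\kappa$ determines all the moments of $\mu$.

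If $\kappa=0$, the moments are those of the Gaussian.
If $\kappa>0$, then $\mu$ is supported in the ball of radius $R:=(1+1/\kappa)^{1/2}$ and not on its boundary, so $d=\int\norm{x}^2\dd\mu<R^2$.
Then $\alpha:=(R^2-d-2)/2>-1$.
The marginals of the weight $(R^2-\norm{x}^2)^\alpha$ on that ball are proportional to $(R^2-t^2)^{1/(2\kappa)-1}$, and so satisfy the same moment recurrence.
In both cases the moments determine the measure.
\end{proof}
\end{thm}

\subsection{A fourth-order operator on the half-plane}\label{ssc:example}
Without compactness, operators of higher order do produce further measures when $d\geq2$.
The measure below belongs to the list in \cite{Casalis96}, and orthogonal polynomials for that list are studied in \cite{Pommeret}.

\begin{proposition}
Let $\nu>0$.
The measure
\[
x_1^{\nu-3/2}\exp\left(-x_1-x_2^2/(2x_1)\right)\dd x\qquad\text{on }(0,\infty)\times\R
\]
is not equivalent to any of the measures \eqref{models}.
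With $w:=1-\partial_1-\partial_2^2/2$, it has the fourth-order spectral operator
\[
P=x_1\,(w-w^2-w\,\partial_2^2)+x_2\,w\,\partial_2+\nu\,(w-1),\qquad\lambda_n=n.
\]
\begin{proof}
The only planar models on a half-plane are the products of a Laguerre and a Hermite weight, whose log-densities have no pole on the boundary.
This proves the first assertion.

The normalized measure $\mu$ has Laplace transform $w(\theta)^{-\nu}$, where $w(\theta)=1-\theta_1-\theta_2^2/2$.
Put $\Psi_\theta(x):=w(\theta)^\nu\exp(\theta\cdot x)$, and use $z:=(1/w-1,\theta_2/w)$ as coordinates near $\theta=0$.
As $w(\theta+\theta')=w(\theta)+w(\theta')-1-\theta_2\theta_2'$,
\[
\int\Psi_\theta\Psi_{\theta'}\dd\mu=(1-z\cdot z')^{-\nu}.
\]
The coefficient of $z^\gamma$ in $\Psi_\theta$ is a polynomial with top-degree part $x^\gamma/\gamma!$.
By the last formula, those with $\abs{\gamma}=n$ span $\cV_n$.
The vector field $z\cdot\nabla_z$ sends $w$ to $w^2-w$, $\theta_2$ to $w\theta_2$, and $\theta_1$ to $w-w^2-w\theta_2^2$.
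Hence $z\cdot\nabla_z\Psi_\theta=P\Psi_\theta$, which is \eqref{spectral} with $\lambda_n=n$.
The principal part of $P$ is $x_1\partial_2^4/4$.
\end{proof}
\end{proposition}

\subsection{Conclusion}
Theorems~\ref{thm:two} and \ref{thm:compact} delimit the reach of arguments based on \eqref{spectral}.
On bounded domains in two or more dimensions, they apply precisely to the bodies $K_J$ with the weights $W^J_\alpha$, whatever the order of the operator.
By Theorem~\ref{thm:Sobolev}, the passage to Sobolev orthogonality through \eqref{Hahn} is available on only one of these bodies in each such dimension, namely the ball.
Corollary~\ref{cor:Magnus} settles the case of one variable.
For nondegenerate positive measures, the one case that we leave open is that of operators of order at least four on unbounded supports in dimension $d\geq2$, where Subsection~\ref{ssc:example} shows that the list is strictly longer.

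\end{document}
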